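\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hy}{\hat{y}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
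\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title[Modules over Jacobian algebras and webs on surfaces]{Generic modules over Jacobian algebras and $\SL_3$-webs on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Jacobian algebras attached to the Fock--Goncharov cluster structure for $\SL_3$-local systems on an unpunctured marked surface. We construct their generically $\tau$-reduced components by gluing modules along the arcs of a triangulation. For every such surface, we prove that the generic Caldero--Chapoton functions are exactly the functions of reduced $\SL_3$-webs, up to frozen factors. Thus the web basis is the generic basis. This is the rank two analogue of the equality of bangle functions and generic functions due to Gei{\ss}, Labardini-Fragoso and Schr\"oer. The main tool is a congruence modulo $p$ between Euler characteristics of generic quiver Grassmannians for a surface and for its cyclic coverings of degree $p$.
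\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parskip2mm

\section{Introduction and main results}\label{sec:intro}

\subsection{Overview}
Let $\Sigma$ be an unpunctured marked surface. Gei{\ss}, Labardini-Fragoso and Schr\"oer \cite{GLFS1} parametrized the generically $\tau$-reduced decorated components of the gentle Jacobian algebra of a triangulation by the laminations of $\Sigma$. They deduced that the generic Caldero--Chapoton functions of \cite{GLS} are the bangle functions. In other words, a basis defined by Euler characteristics of quiver Grassmannians agrees with a basis defined by drawing curves.

The cluster algebra in \cite{GLFS1} belongs to $\SL_2$-local systems on $\Sigma$. Fock and Goncharov \cite{FG} constructed cluster structures in higher rank as well. For $\SL_3$ the natural replacement for multicurves is given by Kuperberg's non-elliptic webs \cite{Ku}. The web basis is known to differ from the dual canonical basis \cite{KK} and from the Satake basis \cite{FKK}. Fomin and Pylyavskyy \cite[Introduction]{FP1} asked, for webs in a disc, whether it is the generic basis.

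We prove that the web basis is the generic basis for every unpunctured marked surface, of any genus and with any number of boundary components. The methods of \cite{GLFS1} rest on the classification of string and band modules and on counting coordinate submodules. They are not available here, since the Jacobian algebras are in general wild. We now describe the results.

\subsection{Generically $\tau$-reduced components}
Let $T$ be a triangulation of $\Sigma$. The Fock--Goncharov quiver $Q_T$ has two vertices on each edge of $T$ and one in each triangle. Its mutable part carries a rigid potential with finite-dimensional Jacobian algebra $A_T$. This algebra is a quotient of an algebra $\hA_T$, which is glued from copies of one $38$-dimensional algebra $B$, one copy for each triangle.

Eight indecomposable $B$-modules correspond to the six oriented corner arcs and the two tripods in a triangle. A \emph{content} $M=(M_\Delta)$ assigns to each triangle a direct sum of these, subject to the conditions in Section~\ref{ss:gluing}. It has a $g$-vector $g(M)$. The ways of gluing the $M_\Delta$ to an $\hA_T$-module $M_t$ are parametrized by the elements $t$ of a connected algebraic group $G$.

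\begin{Thm}[Gluing]\label{thm:glue}
Let $M$ be a content. For generic $t\in G$, the module $A_T\otimes_{\hA_T}M_t$ is a generic module of the generically $\tau$-reduced decorated component whose $g$-vector is the mutable part of $g(M)$.
\end{Thm}

\subsection{Cyclic coverings}
For a dimension vector $d$, let $\chi_d(M)$ be the Euler characteristic of the variety of factor modules of $M_t$ with dimension vector $d$, for generic $t$. A class in $H^1(\Sigma,\Z)$ defines a $\Z/p$-covering $\Sigma_p\to\Sigma$ for each prime $p$. Let $M_p$ and $d_p$ be the pullbacks of $M$ and $d$.

\begin{Thm}[Congruence]\label{thm:cong}
For all sufficiently large primes $p$ we have
\[
\chi_{d_p}(M_p)\equiv\chi_d(M)\pmod p.
\]
\end{Thm}

For the pullback of a single module, such a congruence follows at once from the action of $\Z/p$. The generic gluing on $\Sigma_p$, however, is not a pullback, and the group does not act on its quiver Grassmannians. We obtain a substitute for this action from a wildly ramified field automorphism.

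\subsection{Web functions and generic Caldero--Chapoton functions}
A web $W$ on $\Sigma$ defines, up to sign, a function $[W]$ on the space of decorated $\SL_3$-local systems. A reduced web (Section~\ref{ss:webs}) has a content with respect to $T$, and hence a $g$-vector $g(W)$. We fix the sign of $[W]$ by making its leading coefficient equal to $1$. Let
\[
\cW:=\{m\,[W]\mid W\text{ a reduced web},\ m\text{ a Laurent monomial in the frozen variables}\},
\]
and let $\cG=\{\varphi_g\}$ be the set of generic Caldero--Chapoton functions. The following is our main result.

\begin{Thm}\label{thm:main}
Let $\Sigma$ be an unpunctured marked surface. Then $[W]=\varphi_{g(W)}$ for every reduced web $W$, and
\[
\cW=\cG.
\]
\end{Thm}

In particular, the Euler characteristics of all quiver Grassmannians of generic $A_T$-modules are given by the explicit finite sum \eqref{eq:statesum}.

\begin{Cor}\label{cor:main}
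The following hold:
\begin{itemize}
\item[(i)] The elements of $\cW$, taken up to frozen factors, are in bijection with the generically $\tau$-reduced decorated components of $A_T$.
\item[(ii)] Every cluster monomial belongs to $\cW$.
\item[(iii)] Every automorphism of the ambient field which maps a seed to a seed, preserving the quiver, permutes $\cW$.
\end{itemize}
\end{Cor}

The proof of Theorem~\ref{thm:main} has two parts. If all strands of $W$ cross an arc in the same direction, we can cut along this arc, because the submodules on it form flag varieties. The non-positive curvature of $W$ provides many such arcs. On a disc they are embedded, but on a general surface they intersect themselves. We remove the intersections in a tower of cyclic coverings and return to $\Sigma$ by Theorem~\ref{thm:cong}. Punctures, groups of higher rank and quantizations are not treated.

\subsection{Related work}
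The $\SL_2$ result of \cite{GLFS1} was extended to punctured surfaces with boundary in \cite{GLFW}. The question of Fomin and Pylyavskyy is also discussed in \cite{BDGPTY}, and the relation between webs and cluster monomials on surfaces is studied in \cite{FP2,IY}. Good positions and leading terms of webs are due to \cite{Ku,FS,DS,Kim}, see also \cite{IK}. We recall the leading term computation in Section~\ref{sec:webs}, since we need it in terms of modules. The potentials come from \cite{Go,Ab}.

Building modules from local pieces follows the block decomposition in \cite{GLFS1}. A categorical form of such gluing is developed in \cite{Ch}. Knutson and Zinn-Justin \cite{KZ} showed that puzzles compute Euler characteristics of generic intersections of Schubert cells. This suggested the use of Chern--Schwartz--MacPherson classes in Section~\ref{sec:cut}. The non-positive curvature of webs is exploited in \cite{Ku,FKK}. Theorem~\ref{thm:cong} is in the spirit of Smith theory and of the result of Shub and Sullivan \cite{SS} on fixed point indices of iterates.

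\subsection{Overall structure of the article}
Section~\ref{sec:cluster} recalls the cluster structure and the generic functions. Theorem~\ref{thm:glue} is proved in Section~\ref{sec:jac}. In Section~\ref{sec:webs} we expand web functions in a cluster. Section~\ref{sec:cover} contains the proof of Theorem~\ref{thm:cong}. In Section~\ref{sec:cut} we study cutting along arcs and removing loops. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proof}. Section~\ref{sec:ex} gives an example.

\section{Cluster structures and generic functions}\label{sec:cluster}

\subsection{Marked surfaces}
An \emph{unpunctured marked surface} $\Sigma$ is a compact oriented surface with finitely many marked points on its boundary, at least one on each boundary circle. It need not be connected. Each component has non-empty boundary and is neither a monogon nor a digon. The boundary segments between marked points are the \emph{sides} of $\Sigma$. They are oriented so that $\Sigma$ lies on their left.

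The \emph{edges} of a triangulation $T$ are its \emph{diagonals} and the sides of $\Sigma$. The three edges of a triangle are distinct. The \emph{dual graph} $\Gamma_T$ has the triangles as vertices and the diagonals as edges. It is homotopy equivalent to $\Sigma$. We number the corners of a triangle counterclockwise by $a\in\Z/3$. Its edge $a$ has initial point $a$ and terminal point $a+1$.

\subsection{Seeds}
Let $V=\C^3$. A \emph{decorated local system} is an $\SL(V)$-local system on $\Sigma$, together with a non-zero vector $v$ and a non-zero covector $w$ at each marked point, such that $w(v)=0$. In a triangle put
\[
x_{ab}:=w_a(v_b),\qquad x_c:=\det(v_1,v_2,v_3).
\]
The triangle carries seven vertices $c,s_a,t_a$, with $x_{s_a}:=x_{a,a+1}$ and $x_{t_a}:=x_{a+1,a}$. On a diagonal, the vertex $s$ of one triangle is the vertex $t$ of the other. The vertices on the sides of $\Sigma$ are frozen. The quiver $Q_T$ has vertex set $I$ and, in each triangle, the arrows
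\[
p_a\colon s_a\to c,\qquad q_a\colon c\to t_a,\qquad \beta_a\colon t_a\to s_{a+1}.
\]
For a mutable vertex $u$ let $\hy_u:=\prod_{u'\to u}x_{u'}\big/\prod_{u\to u'}x_{u'}$.

By \cite[Sections~9 and 10]{FG}, the pairs $((x_u)_{u\in I},Q_T)$ are mutation equivalent seeds, and the $\hy_u$ are coordinates on the space of framed $\operatorname{PGL}_3$-local systems. As there are no punctures, every framed local system comes from a decorated one. So the $\hy_u$ are algebraically independent. Mutation at $c$ replaces $x_c$ by
\begin{equation}\label{eq:center}
\det(w_1,w_2,w_3)=x_c^{-1}x_{t_1}x_{t_2}x_{t_3}(1+\hy_c).
\end{equation}

\subsection{Generic Caldero--Chapoton functions}
Let $A$ be the Jacobian algebra of a non-degenerate potential on the mutable part of the quiver of a seed. Assume that $\dim A<\infty$. We compose paths from right to left. For a module $X$, let $\Gr^d(X)$ be the variety of submodules $U$ such that $X/U$ has dimension vector $d$.

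Let $g\in\Z^I$. Choose projective modules with $[P^{-1}]-[P^0]=\sum_u g_u[Ae_u]$, where $u$ runs over the mutable vertices. For generic $f\in\Hom_A(P^{-1},P^0)$ put
\[
F_g:=\sum_d\chi(\Gr^d(\Coker f))\,y^d,\qquad \varphi_g:=x^gF_g(\hy).
\]
This does not depend on the choice of $P^{-1}$ and $P^0$. The modules $\Coker f$ are the generic modules of a generically $\tau$-reduced decorated component. In this way the mutable parts of the vectors $g$ parametrize these components, see \cite[Theorem~1.2]{P} and \cite{DF}. Our conventions are those of \cite[Section~11.3]{GLFS1}.

\begin{Thm}[{\cite[Theorem~1.3]{P}, \cite{GLFS2}}]\label{thm:P}
The set $\cG=\{\varphi_g\mid g\in\Z^I\}$ does not change when the seed and the potential are mutated. It contains all cluster monomials.
\end{Thm}

\section{Jacobian algebras and gluing of modules}\label{sec:jac}

\subsection{The algebra of a triangle}
Add arrows $\alpha_a\colon t_a\to s_a$ to the quiver of a triangle $\Delta$, and let
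\[
S_\Delta:=\sum_a(\alpha_aq_ap_a-\beta_aq_ap_{a+1}).
\]
Let $B$ be the path algebra modulo the cyclic derivatives of $S_\Delta$ with respect to the arrows other than the $\alpha_a$. These relations are
\[
q_ap_{a+1}=0,\qquad \alpha_aq_a=\beta_{a-1}q_{a-1},\qquad p_a\alpha_a=p_{a+1}\beta_a.
\]
They give the following bases of the indecomposable projective modules:
\begin{align*}
P(s_a)&:\quad e_{s_a},\ p_a,\ q_ap_a,\ q_{a+1}p_a,\ \beta_aq_ap_a,\\
P(t_a)&:\quad e_{t_a},\ \alpha_a,\ \beta_a,\ p_a\alpha_a,\ q_{a+1}p_a\alpha_a,\\
P(c)&:\quad e_c,\ q_b,\ \alpha_bq_b\ \ (b\in\Z/3),\ p_1\alpha_1q_1.
\end{align*}
Let $N$ be the cokernel of the map $P(c)\to\bigoplus_aP(s_a)$ sending $e_c$ to $(p_1,p_2,p_3)$.

Both products of $\alpha_a$ and $q_ap_a$ vanish. So these two elements generate a preprojective algebra $\Pi$ of type $A_2$ with vertices $s_a,t_a$. Let $L(u)$ be its $2$-dimensional projective module with top $u$, and write $X|_a$ for the restriction of a $B$-module $X$ to $\Pi$. From the bases we read off the following table, whose last column records the projective presentation.
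\begin{equation}\label{eq:table}
\begin{array}{c|ccc|c}
X& X|_a& X|_{a+1}& X|_{a+2}& g(X)\\ \hline
P(s_a)& L(s_a)& L(t_{a+1})& 0& -e_{s_a}\\
P(t_a)& L(t_a)& L(s_{a+1})& 0& -e_{t_a}\\
P(c)& L(t_a)& L(t_{a+1})& L(t_{a+2})& -e_c\\
N& L(s_a)& L(s_{a+1})& L(s_{a+2})& e_c-e_{s_1}-e_{s_2}-e_{s_3}
\end{array}
\end{equation}
We call $P(s_a)$ and $P(t_a)$ the \emph{corner modules at $a+1$}. We call $P(c)$ and $N$ the \emph{tripod modules}.

\begin{Lem}\label{lem:local}
The following hold:
\begin{itemize}
\item[(i)] The restriction map $\Hom_B(X,X')\to\Hom_\Pi(X|_a,X'|_a)$ is bijective if $X$ is a corner module at $a+1$, or if $X'$ is a corner module at $a$.
\item[(ii)] Let $X$ be a direct sum of corner modules and of copies of one tripod module. Let $P^{-1}\to P^0$ be the sum of the presentations above. Then $\Hom_B(P^0,X)\to\Hom_B(P^{-1},X)$ is surjective.
\end{itemize}
\end{Lem}

\begin{proof}
(i): If $X=P(u)$ with $u\in\{s_a,t_a\}$, both spaces are $X'_u$. The modules $P(s_{a-1})$ and $P(t_{a-1})$ have simple socles at $s_a$ and $t_a$. Since $\dim e_{s_a}B=\dim e_{t_a}B=5$, they are the injective modules at these vertices. So the second case is dual to the first.

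(ii): If $N$ does not occur, then $P^{-1}=0$. Otherwise we need that $X_c=\sum_ap_aX_{s_a}$. This holds for $N$ and for all corner modules.
\end{proof}

\subsection{The algebra of a surface}
Glue the quivers of the algebras $B$ along the diagonals. Each diagonal now carries a $2$-cycle $\alpha,\alpha'$, with one arrow from each adjacent triangle. Let $\hA=\hA_T$ be the path algebra modulo the relations of all copies of $B$ and the relations $\alpha'=qp$ and $\alpha=q'p'$ on each diagonal. Thus an $\hA$-module is a family of $B$-modules whose restrictions to the diagonals are identified.

Let $A=A_T$ be the quotient of $\hA$ by the idempotents of the frozen vertices. Its relations are the cyclic derivatives of the potential $\sum_\Delta S_\Delta-\sum\alpha\alpha'$, restricted to the mutable vertices. Eliminating the $2$-cycles gives a potential $S_T$ on the mutable part of $Q_T$.

\begin{Lem}\label{lem:rigid}
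The algebra $\hA$ is finite-dimensional, $A$ is the Jacobian algebra of $S_T$, and $S_T$ is rigid.
\end{Lem}

\begin{proof}
We first construct the projective module at a vertex $v$ of the universal covering of $\Sigma$. Put $P(v)$ on the triangles containing $v$. Whenever the module on a triangle restricts to $L(u)$ on a further diagonal, put $P(u)$ on the next triangle. By Lemma~\ref{lem:local}(i), the resulting module represents the functor $X\mapsto X_v$. Each of its branches turns to the right in every triangle. So it winds around one marked point and reaches the boundary after finitely many steps. Pushing down to $\Sigma$, we get $\dim\hA e_v<\infty$. The relations are homogeneous if the arrows $p,q$ have degree $1$ and $\alpha,\beta$ have degree $2$. Hence long paths vanish, and completion does not change $A$.

For rigidity it suffices to show that each cycle $\gamma$ of positive length vanishes in $\hA/[\hA,\hA]$. Suppose that it does not. Then all rotations of $\gamma$ are non-zero in $\hA$. If $\gamma$ is contractible in $\Sigma$, we rotate it to start at a vertex $v$ on an edge and lift it to the universal covering. There the projective module at $v$ is $1$-dimensional at $v$, a contradiction.

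Otherwise $\gamma$ defines a deck transformation $h\neq1$, which has an axis in the dual tree. The periodic lift of $\gamma$ meets each diagonal $e$ on the axis. Rotating $\gamma$, we get a non-zero path from $e$ to $he$. By the description of the projective modules, the axis turns right in each triangle between $e$ and $he$. Hence it always turns right. This is impossible, since all marked points lie on the boundary.
\end{proof}

Rigid potentials are non-degenerate, and mutation preserves rigidity and finite dimension of the Jacobian algebra \cite[Corollaries~6.6, 6.11 and 8.2]{DWZ}.

\begin{Lem}\label{lem:unique}
Let $S,S'$ be rigid potentials on a $2$-acyclic quiver $Q$, with finite-dimensional Jacobian algebras. Then there is an isomorphism between these algebras fixing the vertices. In particular, the set $\cG$ defined by $A_T$ does not depend on $T$.
\end{Lem}

\begin{proof}
Let $\mathfrak m$ be the arrow ideal. The automorphisms of $\C Q/\mathfrak m^n$ fixing the vertices act on the vector space of potentials modulo $\mathfrak m^n$. The tangent space to the orbit of $S$ is the image of the Jacobian ideal. By rigidity, the orbits of $S$ and $S'$ are open, so they are equal. Thus the Jacobian ideals correspond to each other modulo $\mathfrak m^{n-1}$, and for large $n$ both contain $\mathfrak m^{n-1}$. The last claim now follows from Theorem~\ref{thm:P}.
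\end{proof}

\subsection{Contents}\label{ss:gluing}
A \emph{content} is a family $M=(M_\Delta)$ of $B$-modules as in Lemma~\ref{lem:local}(ii), such that the two restrictions to each diagonal are isomorphic. For an edge $e$, let $M_e$ be the restriction to $e$. Let $\tp(M_e)\in\Z^I$ be the dimension vector of its top, and define
\[
g(M):=\sum_\Delta g(M_\Delta)+\sum_{e\text{ edge}}\tp(M_e).
\]
For a diagonal $e$, call the adjacent triangles $\Delta_e^-$ and $\Delta_e^+$. Identify both restrictions with $M_e$, and put
\[
G_e:=\Aut_\Pi(M_e),\qquad G:=\prod_{e\text{ diagonal}}G_e.
\]
For $t\in G$, let $M_t$ be the $\hA$-module obtained by identifying each $m\in M_{\Delta_e^-}|_e$ with $t_em\in M_{\Delta_e^+}|_e$. The factor modules of $A\otimes_{\hA}M_t$ are the factor modules of $M_t$ which vanish at the frozen vertices. So Theorem~\ref{thm:glue} gives
\begin{equation}\label{eq:Fg}
F_{g(M)}=\sum_d\chi_d(M)\,y^d,
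\end{equation}
where $d$ runs over the dimension vectors supported on the mutable vertices.

\subsection{Proof of Theorem~\ref{thm:glue}}
Let $P_\Delta^{-1}\to P_\Delta^0$ be the presentation of $M_\Delta$. Define projective $\hA$-modules
\[
P^0:=\bigoplus_\Delta\hA\otimes_BP_\Delta^0,\qquad
P^{-1}:=\bigoplus_\Delta\hA\otimes_BP_\Delta^{-1}\oplus\bigoplus_{e\text{ diagonal}}\hA\otimes_\Pi M_e.
\]
As $M_e$ is projective, we can choose $\Pi$-linear sections $j_e^\pm\colon M_e\to P^0_{\Delta_e^\pm}|_e$. Let $f_t\colon P^{-1}\to P^0$ be given by the presentations of the $M_\Delta$ and by the maps $j_e^--j_e^+t_e$. Then $\Coker f_t$ and $M_t$ have the same homomorphisms to any module, so they are isomorphic.

We claim that the map
\[
\Aut(P^{-1})\times\Aut(P^0)\times G\to\Hom_{\hA}(P^{-1},P^0),\qquad (h,h',t)\mapsto h'f_th
\]
is dominant. The cokernel of its differential in the first two factors is the cokernel of $\Hom(P^0,M_t)\to\Hom(P^{-1},M_t)$. Now
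\[
\Hom(P^{-1},M_t)=\bigoplus_\Delta\Hom_B(P_\Delta^{-1},M_\Delta)\oplus\bigoplus_e\End_\Pi(M_e).
\]
The tangent space of $G$ maps onto the second summand. By Lemma~\ref{lem:local}(ii), $\Hom(P^0,M_t)$ maps onto the quotient by this summand. So the differential is surjective, and the claim holds.

The functor $A\otimes_{\hA}-$ is surjective on homomorphisms between projective modules. Hence $A\otimes f_t$ is isomorphic to a generic presentation. The mutable part of $[P^{-1}]-[P^0]$ is that of $g(M)$. \qed

\section{Web functions}\label{sec:webs}

\subsection{Webs}\label{ss:webs}
A \emph{web} $W$ is an oriented graph embedded in $\Sigma$, whose inner vertices are trivalent sinks or sources. It may have components without vertices, called \emph{loops} and \emph{arcs}. Its univalent ends, the \emph{legs}, lie in the interiors of the sides. An edge joining two trivalent vertices is \emph{internal}.

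The \emph{faces} are the components of $\Sigma\setminus W$. A face is a \emph{boundary face} if it meets $\partial\Sigma$, and an \emph{interior face} otherwise. Each trivalent vertex has three \emph{corners}. The web is \emph{reduced} if the following hold:
\begin{itemize}
\item Each interior face which is a disc has at least six corners.
\item Each face which is a disc, and which meets $\partial\Sigma$ in a single interval inside one side, has at least three corners.
\end{itemize}

To define $[W]$, place the volume form at the sinks and its dual at the sources, and contract along the edges using parallel transport. Slide each leg to the terminal point of its side. There insert $v$ if the leg is incoming, and $w$ if it is outgoing. This defines $[W]$ up to sign.

An \emph{$H$} is the web with two adjacent trivalent vertices and four legs. Inserted into two neighbouring strands of opposite directions, it acts by
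\begin{equation}\label{eq:H}
v\otimes w\mapsto\pm\bigl(w\otimes v-w(v)\,\mathrm{id}\bigr).
\end{equation}
Kuperberg's relations \cite{Ku} resolve crossings and remove interior discs with fewer than six corners. A boundary disc as above with at most one corner gives the function $0$. One with two corners can be removed by \eqref{eq:H}. Hence every product of web functions is a linear combination of functions of reduced webs.

\subsection{Good position}
A \emph{honeycomb} of size $k$ is a triangular piece of the hexagonal lattice with $k$ legs on each of its three edges. Its legs are all incoming or all outgoing. Thicken each diagonal to a strip. A web is in \emph{good position} if each strip contains only parallel strands with $H$'s inserted, and each triangle contains only corner arcs and at most one honeycomb.

\begin{Prop}[\cite{Ku,FS,DS,Kim}]
Every reduced web is isotopic to a web in good position.
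\end{Prop}

Here one minimizes the number of intersections with the diagonals and then pushes $H$'s into the strips. What remains in a triangle is a reduced web, and those have the stated form.

A web $W$ in good position has a content. An arc entering $\Delta$ through edge $a$ and leaving through edge $a+1$ gives $P(s_a)$. The opposite arc gives $P(t_a)$. A honeycomb of size $k$ gives $N^k$ if its legs are incoming, and $P(c)^k$ otherwise. By \eqref{eq:table}, incoming strands on edge $a$ correspond to summands $L(s_a)$, and outgoing strands to summands $L(t_a)$. Let $g(W)$ be the $g$-vector of this content. Every content arises in this way, since $H$'s can permute strands of opposite directions.

\subsection{The state sum}
For edge $1$ of a triangle $\Delta$ with corners $1,2,3$, define a basis $\varepsilon^1$ of $V$ by
\[
\varepsilon^1_0:=\frac{x_{23}}{x_{21}}\,v_1,\qquad
\varepsilon^1_1:=\frac{x_c}{x_{12}x_{21}}\,w_1\times w_2,\qquad
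\varepsilon^1_2:=\frac{x_{13}}{x_{12}}\,v_2.
\]
Then $v_3=\varepsilon_0^1-\varepsilon_1^1+\varepsilon_2^1$, and the determinant of $\varepsilon^1$ is a Laurent monomial. Define $\varepsilon^2$ and $\varepsilon^3$ by rotation. A direct computation gives $\varepsilon^2=(x_{21}/x_{23})\,\varepsilon^1R(\hy_c)$, where
\begin{equation}\label{eq:R}
R(y)=\begin{pmatrix}0&0&1\\0&-1&-1\\y&1+y&1\end{pmatrix},\qquad
R(y)^2=\begin{pmatrix}y&1+y&1\\-y&-y&0\\y&0&0\end{pmatrix},\qquad R(y)^3=y.
\end{equation}
Let the neighbouring triangle have corners $2,1,4$, centre $c'$ and basis $\varepsilon'$ on the common edge. Write $\hy_{ab}$ for $\hy_u$ if $x_u=x_{ab}$. Then $\hy_{21}=x_cx_{24}/(x_{c'}x_{23})$ and $\hy_{12}=x_{c'}x_{13}/(x_cx_{14})$. Comparing the bases, we get
\begin{equation}\label{eq:id}
\mathrm{id}_V=\frac{x_{23}}{x_{24}}\Bigl(\varepsilon_2'\otimes(\varepsilon_0^1)^*-\hy_{21}\,\varepsilon_1'\otimes(\varepsilon_1^1)^*+\hy_{21}\hy_{12}\,\varepsilon_0'\otimes(\varepsilon_2^1)^*\Bigr).
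\end{equation}
The first term equals $v_1\otimes w_2/x_{21}$.

Let $W$ be in good position. Attach each strip to one of its two triangles, so that $W$ is cut into pieces $W_\Delta$. A \emph{state} $\br$ assigns a number $r\in\{0,1,2\}$ to each strand on each edge. We evaluate $W_\Delta$ on $\br$ by inserting $\varepsilon^a_{2-r}$ at an incoming leg on edge $a$, and $(\varepsilon^a_r)^*$ at an outgoing leg. Consider a strand corresponding to $L(u)$, and let $u'$ be the other vertex on its edge. Its \emph{weight} is $1$, $-y_u$ or $y_uy_{u'}$ for $r=0$, $1$ or $2$, respectively. Let $\operatorname{wt}(\br)$ be the product of these weights.

\begin{Prop}\label{prop:state}
There are polynomials $\theta_\Delta(\br)\in\Z[y_c]$, depending only on $W_\Delta$ and on the states of its legs, such that $\theta_\Delta(0)$ has constant term $1$ and
\begin{equation}\label{eq:statesum}
[W]=\pm x^{g(W)}F_W(\hy),\qquad F_W:=\sum_{\br}\operatorname{wt}(\br)\prod_\Delta\theta_\Delta(\br).
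\end{equation}
The sum runs over the states which are zero on the sides of $\Sigma$. In particular, $F_W$ has constant term $1$.
\end{Prop}

\begin{proof}
We show that the value of $W_\Delta$ on $\br$ is $m_\Delta\,\theta_\Delta(\br)(\hy_c)$ with $\theta_\Delta$ as stated, where $m_\Delta$ is a signed Laurent monomial independent of $\br$. By \eqref{eq:H}, an $H$ acts on states by an integer matrix and preserves the zero state up to sign. So it suffices to treat arcs and honeycombs.

By \eqref{eq:R}, the transition matrices between the three bases, and between their duals, are given by $R$ or $R^2$ up to monomial factors. This settles the arcs, because the upper right entries of $R$ and $R^2$ are $1$. It also shows that the values of a honeycomb lie in a fixed monomial multiple of $\Z[\hy_c]$.

Suppose that all legs on edge $a$ of a honeycomb of size $k$ receive the same argument $u_a$. The value is an invariant of degree $k$ in each $u_a$, so it is a multiple of $\det(u_1,u_2,u_3)^k$. The factor is a signed count of the edge colourings by $1,2,3$ in which the legs on edge $a$ have colour $a$. There is exactly one such colouring: row by row, the edges of colour $a$ are forced to be those parallel to these legs. So the factor is $\pm1$. For the zero state, the determinant is formed from the last columns of $1,R,R^2$, or from their first rows. It equals $\pm1$ or $\pm(1+\hy_c)$, as required.

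Inserting \eqref{eq:id} on every strand crossing a diagonal gives \eqref{eq:statesum} with some monomial in front. To find this monomial, use the first term $v_1\otimes w_2/x_{21}$ of \eqref{eq:id}. Each leg on edge $a$ of a triangle then receives $v_{a+1}$ or $w_{a+1}$. The pieces corresponding to $P(s_a)$, $P(t_a)$, $N$ and $P(c)$ have the leading monomials
\[
x_{t_{a+1}},\qquad x_{s_{a+1}},\qquad x_c,\qquad x_c^{-1}x_{t_1}x_{t_2}x_{t_3},
\]
the last one by \eqref{eq:center}. By \eqref{eq:table}, the exponent is $g(X)+\sum_b\tp(X|_b)$ in each case. Each diagonal $e$ contributes the further exponent $-\tp(M_e)$. The total is $g(W)$.
\end{proof}

From now on the sign in \eqref{eq:statesum} is taken to be $+$. We call a web in good position \emph{generic} if $F_W=F_{g(W)}$.

\begin{Lem}\label{lem:indep}
A web in good position is generic if and only if one of $\pm[W]$ lies in $\cG$. In particular, this property depends neither on $T$ nor on the good position.
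\end{Lem}

\begin{proof}
Suppose that $x^gF(\hy)=\pm x^{g'}F'(\hy)$, where $F$ and $F'$ have constant term $1$. Then $x^{g-g'}$ and $x^{g'-g}$ are both monomials in the $\hy_u$ with non-negative exponents. By algebraic independence, $g=g'$, the sign is $+$, and $F=F'$. Now use Lemma~\ref{lem:unique}.
\end{proof}

\begin{Lem}\label{lem:base}
Let $W$ be a disjoint union of arcs and tripods with at most one leg on each side. Then $W$ is generic.
\end{Lem}

\begin{proof}
After sliding, the legs end at distinct marked points. So there is a triangulation in which the arcs are edges and the tripods span triangles. Mutate at the centres of the triangles whose tripods have outgoing legs. By \eqref{eq:center}, $\pm[W]$ is a monomial in the resulting seed.
\end{proof}

\section{Cyclic coverings}\label{sec:cover}

Fix a content $M$ and a dimension vector $d$. Represent the given class in $H^1(\Sigma,\Z)$ by integers $n_e$, one for each diagonal. Then $\Sigma_p$ has triangles $(\Delta,i)$ with $i\in\Z/p$, and $(\Delta_e^-,i)$ is glued to $(\Delta_e^+,i+n_e)$.

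Let $Y_e$ be the variety of submodules of $M_e$. Put $\cZ:=\prod_\Delta\Gr^{d}(M_\Delta)$, where $d$ is restricted to each triangle, and let $r_e^\pm\colon\cZ\to Y_e$ be the two restriction maps. All of this is defined over $\Q$. For $m\in\{1,p\}$, a locally closed subset $Z\subseteq\cZ$ and $t\in G^m$, define
\begin{equation}\label{eq:Xm}
X_m(Z,t):=\{(z_i)_{i\in\Z/m}\in Z^m\mid r_e^+(z_{i+n_e})=t_{e,i}\,r_e^-(z_i)\text{ for all }e,i\}.
\end{equation}
Theorem~\ref{thm:cong} compares the generic Euler characteristics of $X_1(\cZ,t)$ and $X_p(\cZ,t)$.

\subsection{Normal forms}
Write $M_e=(C\otimes L(u))\oplus(D\otimes L(u'))$ with vector spaces $C$ and $D$, and fix bases. The group $G_e$ contains $\GL(C)\times\GL(D)$ and its diagonal torus.

\begin{Lem}\label{lem:nf}
Let $Z$ be an irreducible variety and $r\colon Z\to Y_e$ a morphism, both over $\Qb$. After replacing $Z$ by a dense open subset, there are finitely many factorizations
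\[
r(z)=k(z)\,\delta(z)\,o
\]
with $o\in Y_e(\Q)$, with $k$ a morphism to $\GL(C)\times\GL(D)$ and $\delta$ a morphism to the diagonal torus, such that the following hold:
\begin{itemize}
\item[(i)] Each entry of $k$ and $\delta$ is either zero or nowhere zero.
\item[(ii)] Let $K\supseteq\Qb$ be a valued field with valuation ring $\cO$, and let $z\in Z(K)$. Then $k(z)\in G_e(\cO)$ for one of the factorizations.
\end{itemize}
\end{Lem}

\begin{proof}
At both vertices, $M_e$ is $C\oplus D$. The arrows $u\to u'$ and $u'\to u$ act as the projections onto $C$ and onto $D$. A submodule is therefore the same as flags $C'\subseteq C''\subseteq C$ and $D'\subseteq D''\subseteq D$ together with linear maps
\[
C'\to D/D'',\qquad D'\to C/C''.
\]
Apply Gaussian elimination over the function field of $Z$. First make the two flags standard. Then diagonalize the two linear maps by row and column operations in the four independent blocks $C'$, $D/D''$, $D'$ and $C/C''$. Finally scale the non-zero entries to $1$ by a diagonal matrix. This gives a factorization.

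Do this for all of the finitely many choices of non-zero pivots. Shrink $Z$ so that all non-zero functions which occur are units. For a given $z$, always choose a pivot of maximal absolute value. Then all elementary operations are invertible over $\cO$.
\end{proof}

\subsection{Reduction to counting points}
By Noetherian induction we partition $\cZ$ into smooth irreducible strata $Z$, defined over $\Qb$, with two properties. First, Lemma~\ref{lem:nf} holds on $Z$ for all $r_e^\pm$. In particular, each $r_e^\pm(Z)$ lies in a single $G_e$-orbit. Second, $Z$ is a closed subvariety of a torus whose coordinates $f_1,\dots,f_n$ include all non-zero entries of the factorizations.

The variety $X_p(\cZ,t)$ is partitioned according to the sequence of strata containing the $z_i$. The generic Euler characteristic of a part is invariant under cyclic shift of the sequence. So the non-constant sequences contribute a multiple of $p$, and it suffices to prove the congruence for one stratum $Z$. We may assume that $r_e^+(Z)$ and $r_e^-(Z)$ lie in the same orbit $O_e$ for each $e$, since otherwise both varieties are empty.

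Regard $\omega\in\mathbb A^n$ as the form $\sum_j\omega_j\dlog f_j$. Let $\cI_m$ be the variety of tuples $(z_i,t_i,\lambda_i,\omega_i)_{i\in\Z/m}$ such that $(z_i)\in X_m(Z,t)$, such that $\lambda_{e,i}$ is a cotangent vector of $O_e$ at $r_e^+(z_{i+n_e})$, and such that
\begin{equation}\label{eq:crit}
\omega_i|_{T_{z_i}Z}=\sum_e\bigl((r_e^+)^*\lambda_{e,i-n_e}-(t_{e,i}r_e^-)^*\lambda_{e,i}\bigr)\qquad\text{for all }i.
\end{equation}
Choosing successively $z$, $t$, $\lambda$ and $\omega$, we see that $\cI_m$ is smooth of dimension $m(\dim G+n)$. Let $D_m$ be the number of points in the generic fibre of the projection
\[
\pi_m\colon\cI_m\to(G\times\mathbb A^n)^m.
\]
We use the following result.

\begin{Thm}[{\cite[Theorem~1]{Hu}}]
Let $X$ be a smooth closed subvariety of pure dimension $l$ in a complex torus. Then a generic invariant $1$-form on the torus has exactly $(-1)^l\chi(X)$ zeros on $X$.
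\end{Thm}

For generic $t$, the equations \eqref{eq:Xm} are transversal by Kleiman's theorem \cite{Kl}. So $X_m(Z,t)$ is smooth of pure dimension $ml$ or empty, where $l=\dim Z-\sum_e\dim O_e$. Equation \eqref{eq:crit} says that $(\omega_i)$ vanishes on its tangent space, and the multiplier $\lambda$ is then unique. Hence
\[
\chi(X_m(Z,t))=(-1)^{ml}D_m.
\]
For odd $p$ it remains to show that $D_p\equiv D_1\pmod p$.

\subsection{Two estimates}
Choose a dense open subset $U\subseteq G\times\mathbb A^n$ over which $\pi_1$ is finite \'etale. Let $\cX$ be the smooth variety of pairs $(z,t)$ with $z\in X_1(Z,t)$. By resolution of singularities and generic smoothness, there is a dense open subset $U_0\subseteq G$ over which $\cX$ is the complement of a relative normal crossing divisor in a smooth proper family $\overline{\cX}\to U_0$.

Extend the $p$-adic valuation to $\Qb$. For large $p$, all these data extend over the valuation ring of $\Qb$ with the same properties, and $U$ and $U_0$ have non-empty special fibres. We also require that $Z$ and the maps $G_e\times O_e\to O_e\times O_e$ stay smooth. Then \eqref{eq:Xm} and \eqref{eq:crit} define a smooth model of $\cI_p$.

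Let $\Kb$ be an algebraically closed valued field extending $\Qb$, with valuation ring $\cO$. We give $\Kb^n$ and the dual of $\mathfrak g=\bigoplus_e\End_\Pi(M_e)$ the maximum norms for their standard bases. For a cotangent vector $\lambda$ of $O_e$ at a point $o$, define $\mu(\lambda)\in\mathfrak g^*$ by $\mu(\lambda)(\xi)=\lambda(\xi\cdot o)$. The map $\mu$ is injective on each cotangent space. For a tuple $\lambda=(\lambda_e)$ put $\mu(\lambda):=\sum_e\mu(\lambda_e)$.

\begin{Lem}\label{lem:est}
The following hold:
\begin{itemize}
\item[(i)] Let $z\in Z(\Kb)$, and let $\nu$ be a cotangent vector at $r_e^+(z)$. Then there is some $\eta\in\Kb^n$ with $\eta|_{T_zZ}=(r_e^+)^*\nu$ and $|\eta|\le|\mu(\nu)|$.
\item[(ii)] If $(z,t,\lambda,\omega)\in\cI_1(\Kb)$ and $t\in U_0(\cO)$, then $|\mu(\lambda)|\le|\omega|$.
\end{itemize}
\end{Lem}

\begin{proof}
(i): Choose a factorization $r_e^+=k\delta o$ with $k(z)\in G_e(\cO)$. Then
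\[
(r_e^+)^*\nu=\mu(\nu)\bigl(dk\,k^{-1}+k\,(\dlog\delta)\,k^{-1}\bigr).
\]
The non-zero entries of $dk$ have the form $f_j\dlog f_j$ with $|f_j(z)|\le1$. So the argument of $\mu(\nu)$ is an $\cO$-linear combination of the $\dlog f_j$.

(ii): By properness, $(z,t)$ extends to an $\cO$-point of $\overline{\cX}$. Let $\xi\in\mathfrak g(\cO)$. The tangent vector $\xi t$ of $U_0$ lifts to an integral logarithmic tangent vector of $\overline{\cX}$. Let $\dot z$ be its component in $T_zZ$. The forms $\dlog f_j$ are logarithmic, so $|\dlog f_j(\dot z)|\le1$. Differentiating \eqref{eq:Xm} and using \eqref{eq:crit} gives $\mu(\lambda)(\xi)=\omega(\dot z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cong}}

\emph{Step 1: A wild automorphism.}
The group $G$ is open in the affine space $\mathfrak g$. Let $K$ be the function field of $(G\times\mathbb A^n)^p$ over $\Qb$. Let $b_i=(t_i,\omega_i)$ be the coordinates of the $i$th factor, and let $\sigma$ be the automorphism $b_i\mapsto b_{i+1}$. With a primitive $p$th root of unity $\zeta$, write
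\[
b_i=\kappa_0+p\sum_{j=1}^{p-1}\zeta^{ij}\kappa_j.
\]
Give $K$ the Gauss valuation with respect to the coordinates of $\kappa_0,\dots,\kappa_{p-1}$. Then all $b_i$ reduce to the generic point $\bar b$ of $G\times\mathbb A^n$ in characteristic $p$. We have $\sigma(\kappa_j)=\zeta^j\kappa_j$ and $|\zeta-1|<1$. Therefore $|\sigma f-f|<|f|$ for all $f\in K^*$.

Extend the valuation to an algebraic closure $\Kb$. The wild ramification group of $\Kb/K^\sigma$ is a pro-$p$ group which maps onto that of $K/K^\sigma$, see \cite[Chapter~II, \S9]{N}. So it contains an extension $\rho$ of $\sigma$, and
\begin{equation}\label{eq:wild}
|\rho f-f|<|f|\qquad\text{for all }f\in\Kb^*.
\end{equation}
Let $S$ be the set of $\Kb$-points of $\cI_p$ over $(b_i)$, so that $|S|=D_p$. The formula $(\Phi s)_{i+1}:=\rho(s_i)$ defines a permutation $\Phi$ of $S$ whose order is a power of $p$. Thus $D_p\equiv|S^\Phi|\pmod p$.

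\emph{Step 2: Fixed points are integral.}
Let $s\in S^\Phi$, and write $s_0=(z,t,\lambda,\omega)$. Then $s_i=\rho^is_0$. Hence
\[
\rho^{n_e}r_e^+(z)=t_er_e^-(z),\qquad
\omega|_{T_zZ}=\sum_e\bigl((r_e^+)^*\rho^{-n_e}\lambda_e-(t_er_e^-)^*\lambda_e\bigr).
\]
Write $r_e^+(z)=k\delta o$ with $k\in G_e(\cO)$, and put
\[
h_e:=\rho^{n_e}(k)\,\rho^{n_e}(\delta)\,\delta^{-1}k^{-1}.
\]
Then $\rho^{n_e}r_e^+(z)=h_er_e^+(z)$. By \eqref{eq:wild}, $h_e$ lies in $G_e(\cO)$ and reduces to the identity. Define
\[
t_e':=h_e^{-1}t_e,\qquad \lambda_e':=h_e^*\lambda_e,\qquad \nu_e:=\rho^{-n_e}\lambda_e-\lambda_e'.
\]
We have $\mu(\lambda_e')=\mu(\lambda_e)\circ\operatorname{Ad}(h_e)$. Together with \eqref{eq:wild}, this gives $|\mu(\lambda')|=|\mu(\lambda)|$, and $|\mu(\nu)|<|\mu(\lambda)|$ unless $\lambda=0$.

By Lemma~\ref{lem:est}(i) there is some $\eta$ representing $\sum_e(r_e^+)^*\nu_e$ with $|\eta|\le|\mu(\nu)|$. Then
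\[
s':=(z,t',\lambda',\omega-\eta)\in\cI_1(\Kb).
\]
The reduction of $t'$ is generic, so Lemma~\ref{lem:est}(ii) gives $|\mu(\lambda)|\le\max\{|\omega|,|\eta|\}$. It follows that $|\mu(\lambda)|\le|\omega|\le1$ and $|\eta|<1$. Thus $\pi_1(s')$ is integral and reduces to $\bar b$, so it lies in $U(\cO)$. As $\pi_1$ is finite over $U$, the point $s'$ is integral.

Let $\bar s\in\pi_1^{-1}(\bar b)$ be the reduction of $s'$. Since $h_e$ reduces to the identity, $s_0$ is integral with reduction $\bar s$. By \eqref{eq:wild}, the same holds for all $s_i$. So $s$ reduces to the diagonal point $(\bar s,\dots,\bar s)$.

\emph{Step 3: Lifting diagonal points.}
Conversely, let $\bar s$ be one of the $D_1$ geometric points of $\pi_1^{-1}(\bar b)$. The kernel of $d\pi_p$ at $(\bar s,\dots,\bar s)$ is a representation of $\Z/p$ in characteristic $p$. If it were non-zero, it would contain a non-zero invariant vector. Such a vector is diagonal, so it lies in the kernel of $d\pi_1$ at $\bar s$. But that kernel is zero.

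Hence $\pi_p$ is \'etale at $(\bar s,\dots,\bar s)$. By Hensel's lemma this point has exactly one lift in $S$. By uniqueness, the lift is fixed by $\Phi$. Together with Step~2, this gives $|S^\Phi|=D_1$. \qed

\begin{Cor}\label{cor:descent}
Let $W$ be in good position. Suppose that its preimage $W_p$ in $\Sigma_p$ is generic for infinitely many primes $p$. Then $W$ is generic.
\end{Cor}

\begin{proof}
By \eqref{eq:statesum}, the coefficient of $y^{d_p}$ in $F_{W_p}$ is a sum of integers indexed by states. The group $\Z/p$ permutes the states and preserves the summands. A fixed state is the pullback of a state of $W$, and its summand is the $p$th power of the corresponding summand for $W$. So this coefficient is congruent modulo $p$ to the coefficient of $y^d$ in $F_W$. By \eqref{eq:Fg} and Theorem~\ref{thm:cong}, the coefficients of $y^d$ in $F_W$ and in $F_{g(W)}$ are congruent modulo infinitely many primes.
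\end{proof}

\section{Cutting surfaces and removing loops}\label{sec:cut}

\subsection{Adding marked points}
Glue a triangulated polygon to a side $e$ of $\Sigma$. Prolong the legs of $W$ on $e$ by disjoint arcs to the other sides of the polygon. This amounts to adding marked points on $e$. Let $W^+$ be the new web.

\begin{Lem}\label{lem:subdiv}
If $W$ is in good position and $W^+$ is generic, then $W$ is generic.
\end{Lem}

\begin{proof}
Set $y_u=0$ for all vertices $u$ of the polygon, including those on $e$. By \eqref{eq:statesum}, this turns $F_{W^+}$ into $F_W$. By \eqref{eq:Fg}, it turns $F_{g(W^+)}$ into $F_{g(W)}$.
\end{proof}

\subsection{Cutting along a pure diagonal}
Let $X$ be a product of partial flag varieties of general linear groups, and let $E:=H_*(X,\Q)$. Consider the bilinear form
\[
\mathsf B(a,a'):=\deg\bigl(c(TX)^{-1}\cap(a\cdot a')\bigr),
\]
also regarded as a linear form on $E\otimes E=H_*(X\times X,\Q)$. Let $c_*$ be the Chern--Schwartz--MacPherson transformation. It is compatible with exterior products. For a constructible function $f$ on $X\times X$ and a generic element $t$ of the product of general linear groups, we have
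\begin{equation}\label{eq:csm}
\int_Xf(U,tU)\,d\chi=\mathsf B(c_*(f)).
\end{equation}
Indeed, by \cite{Kl} the graph of $t$ is transversal to a Whitney stratification adapted to $f$. Its normal bundle is $TX$. So \eqref{eq:csm} is Sch\"urmann's formula for non-characteristic pullbacks \cite[Theorem~1.4]{Sch}.

Let $W$ be in good position. A diagonal $e$ is \emph{pure} if $W$ crosses it $k\ge1$ times, always in the same direction. Cut $\Sigma$ along $e$. We get a web $W'$ with outgoing legs on a new side $e^+$ and incoming legs on a new side $e^-$.

Let $\Theta^+$ and $\Theta^-$ be polygons with corners $z_{-1},z_0,z_1,\dots,z_k,z_{k+1}$ and base $(z_{k+1},z_{-1})$. Each contains $k$ disjoint arcs, joining the base to the sides $(z_{j-1},z_j)$ for $1\le j\le k$. At the base, these arcs are outgoing in $\Theta^+$ and incoming in $\Theta^-$. Triangulate the polygons so that the triangle on the base has apex $z_0$. Let $W^\sharp$ be obtained from $W'$ by gluing $\Theta^-$ to $e^+$ and $\Theta^+$ to $e^-$.

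\begin{Prop}\label{prop:cut}
If $e$ is pure and $W^\sharp$ is generic, then $W$ is generic.
\end{Prop}

\begin{proof}
We have $M_e=L(u)^k$ and $G_e=\GL_k(\C)$. Fix a dimension vector $d=(d_u,d_{u'})$ on $e$. Then $X:=\Gr^d(M_e)$ is a variety of two-step flags in $\C^k$.

Let $\mathsf S$ be the $\Q$-vector space with basis the states on $e$ of weight $\pm y^d$. Let $\mathsf b$ be the diagonal form on $\mathsf S$ given by the signs of these weights. The spaces $\mathsf S$ and $E=H_*(X,\Q)$ have the same dimension, namely the multinomial coefficient for $(k-d_u,\,d_u-d_{u'},\,d_{u'})$.

Form the state sum of $\Theta^\pm$ with the state on the base left free. Its coefficients are vectors $\theta^\pm_i\in\mathsf S$, indexed by the monomials in the inner variables $y$ of $\Theta^\pm$. These vectors span $\mathsf S$. Indeed, up to a common factor, the state sum lists the coordinates of a tensor $u_1\otimes\dots\otimes u_k$, where $u_j$ is the vector or covector at $z_j$. The basis used for this depends only on the decorations at $z_{-1}$, $z_0$ and $z_{k+1}$, and the $u_j$ are arbitrary.

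Next, glue the modules inside $\Theta^\pm$. To $U\in X$ assign the Euler characteristic of the variety of submodules which restrict to $U$ on the base and have a given codimension vector elsewhere, zero on the other sides. Applying $c_*$, we get classes $c_i^\pm\in E$, with the same indices $i$. In the same way, $W'$ yields tensors $\theta_j\in\mathsf S\otimes\mathsf S$ and classes $c_j\in E\otimes E$, where the first factor belongs to $e^+$. We choose the inner gluings generically. Then \eqref{eq:csm} computes the generic Euler characteristics for each of the three webs $\Theta^+\cup\Theta^-$, $W^\sharp$ and $W$.

The web $\Theta^+\cup\Theta^-$ is generic by Lemma~\ref{lem:base}. Hence
\[
\mathsf b(\theta_i^+,\theta_{i'}^-)=\mathsf B(c_i^+,c_{i'}^-)\qquad\text{for all }i,i'.
\]
Choose bases of $\mathsf S$ among the $\theta_i^+$ and among the $\theta_{i'}^-$. The corresponding classes have the same invertible Gram matrix, so they are bases of $E$. We obtain isomorphisms $\iota^\pm\colon\mathsf S\to E$ which identify $\mathsf b$ with $\mathsf B$ and send every $\theta_i^\pm$ to $c_i^\pm$.

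Since $W^\sharp$ is generic, the pairing of $\theta_j$ with $\theta_i^-\otimes\theta_{i'}^+$ equals the pairing of $c_j$ with $c_i^-\otimes c_{i'}^+$, for all $i$ and $i'$. Therefore $c_j=(\iota^+\otimes\iota^-)(\theta_j)$, and $\mathsf B(c_j)=\mathsf b(\theta_j)$. As $d$ and $j$ vary, these numbers are the coefficients of $F_{g(W)}$ and of $F_W$.
\end{proof}

\subsection{Loops}

\begin{Lem}\label{lem:product}
Let $W$ be in good position, and let $W=W_0\sqcup\ell$ with a loop $\ell$. If $W_0$ and $\ell$ are generic, then $W$ is generic.
\end{Lem}

\begin{proof}
Clearly $F_W=F_{W_0}F_\ell$. Let $M^0$ and $M^\ell$ be the contents of $W_0$ and $\ell$. The polynomial $\sum_d\chi(\Gr^d(X))y^d$ is multiplicative for direct sums. So it suffices to show that the generic gluing of $M^0\oplus M^\ell$ is isomorphic to a direct sum of generic gluings of $M^0$ and $M^\ell$.

The group $\prod_\Delta\Aut(M^0_\Delta\oplus M^\ell_\Delta)$ acts on the set of gluings. By considering tangent spaces, it is enough to find one split gluing for which the difference of the two restrictions
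\[
\partial\colon\bigoplus_\Delta\Hom_B(M'_\Delta,M''_\Delta)\to\bigoplus_{e\text{ diagonal}}\Hom_\Pi(M'_e,M''_e)
\]
is surjective, both for $(M',M'')=(M^0,M^\ell)$ and for $(M',M'')=(M^\ell,M^0)$.

Assign the legs of each honeycomb arbitrarily to its tripod modules. Match the strands across each strip by treating every $H$ as a crossing. Glue matched strands by the identity, except for one strand of $\ell$, where we use a scalar $\lambda$.

The target of $\partial$ has a basis indexed by the pairs consisting of a strand of $M'$ and a strand of $M''$ on the same diagonal. The order of these two strands is the same on both sides of the strip, because $W_0$ does not meet $\ell$. So there is exactly one adjacent triangle in which the strand of $M'$ is nearer to the terminal point $a+1$ of the edge. We say that the pair \emph{selects} this triangle.

Let $X'$ and $X''$ be the summands in the selected triangle which contain the two strands. They are not both tripod modules. So $X'$ is a corner module at $a+1$, or $X''$ is a corner module at $a$. By Lemma~\ref{lem:local}(i), the basis vector extends to a homomorphism $X'\to X''$. These two summands have at most one other edge in common. On that edge the strand of $M'$ is nearer to the initial point. Hence the pair found there selects the next triangle.

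On the homomorphisms just chosen, $\partial$ is a square matrix with invertible diagonal entries and with at most one other non-zero entry in each column. Following these other entries, we move along $\ell$ without turning back. So each cycle of entries winds around $\ell$ a non-zero number of times. The determinant is therefore a product of non-zero monomials in $\lambda$ and of factors $1-\kappa\lambda^j$, with constants $\kappa$ and with $j\neq0$. It is non-zero for general $\lambda$.
\end{proof}

\begin{Lem}\label{lem:loop}
Every loop $\ell$ in good position is generic.
\end{Lem}

\begin{proof}
The loop is a cyclically reduced closed walk in $\Gamma_T$. Let $\Gamma_\ell$ be its image. Among loops of a given length, on all surfaces, we use downward induction on the number of vertices and edges of $\Gamma_\ell$.

Suppose that $\Gamma_\ell$ is a circle. An embedded essential loop is primitive, so $\ell$ crosses each diagonal at most once. The claim follows from Proposition~\ref{prop:cut} and Lemma~\ref{lem:base}.

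Otherwise $H_1(\Gamma_\ell)$ has rank at least two. Choose a class in $H^1(\Sigma,\Z)$ which vanishes on $\ell$ but not on $H_1(\Gamma_\ell)$. For large $p$, the preimage of $\ell$ in $\Sigma_p$ consists of $p$ loops of the same length. Their images are larger than $\Gamma_\ell$, since $\Gamma_\ell$ does not lift. By induction and Lemma~\ref{lem:product}, this preimage is generic. Now apply Corollary~\ref{cor:descent}.
\end{proof}

\section{Web functions are generic}\label{sec:proof}

\subsection{Straight paths}
Let $W$ be a reduced web without loops. A \emph{straight path} is a path which crosses $W$ transversally at least once, and only in internal edges, and which obeys the following rule. Between two consecutive crossings it runs inside an interior face, close to the boundary of that face, and passes exactly three corners on its left. The edges along the boundary of a face alternate in direction. So $W$ crosses a straight path always in the same direction.

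\begin{Lem}\label{lem:embedded}
A lift of a straight path to the universal covering of $\Sigma$ visits no face twice.
\end{Lem}

\begin{proof}
The lifted web has no compact component without legs. Indeed, suppose that an innermost one has $\mathsf v$ vertices and $\mathsf e=3\mathsf v/2$ edges. Counting corners gives $3\mathsf v\ge6(\mathsf e-\mathsf v+1)=3\mathsf v+6$, which is absurd. So the compact interior faces are discs with at least six corners.

Suppose that a face is visited twice. Take a shortest such part of the path and close it up inside that face. We get a simple closed curve which crosses the web $m\ge1$ times, always in the same direction. Suppose that the enclosed disc contains $\mathsf v$ vertices and $\mathsf e$ complete edges. Then $3\mathsf v=2\mathsf e+m$, and the disc contains at least $\mathsf e-\mathsf v+1$ complete faces.

The curve passes through $m-1$ faces according to the rule. Each of them has at least three corners inside the disc. For a compact face there are at least three on either side of the path. For a non-compact face, the part inside the disc is the one with the three corners. Hence
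\[
3\mathsf v\ge6(\mathsf e-\mathsf v+1)+3(m-1)=3\mathsf v+3,
\]
a contradiction.
\end{proof}

We draw straight paths so that their lifts to the universal covering are embedded. A \emph{slicing} of $W$ is a finite sequence of straight paths $\gamma_1,\dots,\gamma_r$ such that the following hold:
\begin{itemize}
\item Each end of $\gamma_j$ lies in a boundary face or in a face visited by some $\gamma_i$ with $i<j$.
\item Each internal edge is crossed by some $\gamma_j$.
\end{itemize}
The slicing is \emph{simple} if each $\gamma_j$ is embedded. Different paths may meet.

\begin{Lem}\label{lem:slicing}
Every reduced web without loops has a slicing.
\end{Lem}

\begin{proof}
Call a face \emph{open} if it is a boundary face or has been visited by an earlier path. Suppose that some internal edge has not been crossed. Then there is such an edge next to an open face. This is clear if all faces are open. Otherwise take an edge between an open face and a face which is not open.

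Start in the open face, cross this edge, and follow the rule until an open face is reached. The rule is injective on directed crossings of edges, and it never produces the first crossing. So the path is finite. Repeat this until all internal edges are crossed.
\end{proof}

\begin{Prop}\label{prop:simple}
A reduced web without loops which has a simple slicing is generic.
\end{Prop}

\begin{proof}
We use induction on the number of internal edges, for all surfaces at once. By Lemma~\ref{lem:subdiv}, we may add marked points to the boundary as needed. In particular, we may assume that each side has at most one leg. If there are no internal edges, Lemma~\ref{lem:base} applies.

Otherwise, both ends of $\gamma_1$ lie in boundary faces. Prolong $\gamma_1$ inside these faces to an embedded arc $e$ joining two distinct and non-adjacent marked points. Cutting along $e$ gives a marked surface with a web $W'$.

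We claim that $W'$ is reduced. Its interior faces are interior faces of $W$. Consider a disc face which meets the boundary only between two consecutive legs on $e^+$ or $e^-$. It is cut off from an interior face of $W$ by one passage of $\gamma_1$. It therefore has three corners, or it is the complement of three corners in a disc with at least six. This proves the claim.

Put $W'$ in good position for some triangulation, and glue again. Then $W$ is in good position and $e$ is a pure diagonal. The web $W^\sharp$ is reduced, has no loops, and has fewer internal edges than $W$.

Break the paths $\gamma_2,\dots,\gamma_r$ at the faces which have become boundary faces. Discard the pieces which consist of a single crossing of an edge that has been cut. The remaining pieces form a simple slicing of $W^\sharp$. So $W^\sharp$ is generic by induction, and $W$ is generic by Proposition~\ref{prop:cut} and Lemma~\ref{lem:indep}.
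\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $W$ be a reduced web in good position. Removing a loop leaves a reduced web, since the faces next to a loop are not discs. By Lemmas~\ref{lem:product} and \ref{lem:loop}, we may assume that $W$ has no loops.

Choose a slicing $\gamma_1,\dots,\gamma_r$, and suppose that each $\gamma_j$ crosses the diagonals at most $n_0$ times. Let $\Sigma'\to\Sigma$ be any finite covering, with the induced triangulation. The preimage $W'$ of $W$ is reduced. The lifts of $\gamma_1$, followed by the lifts of $\gamma_2$ and so on, form a slicing of $W'$. We show that $W'$ is generic by downward induction on the girth of the dual graph $\Gamma'$ of $\Sigma'$, that is, on the minimal length of a cycle.

Assume that the girth exceeds $n_0$, or that $\Gamma'$ is a forest. By Lemma~\ref{lem:embedded}, a self-intersection of a lift of $\gamma_j$ would give a non-contractible closed path with at most $n_0$ crossings of diagonals. So the slicing is simple, and Proposition~\ref{prop:simple} applies.

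Otherwise choose a class in $H^1(\Sigma',\Z)$ which is non-zero on each of the finitely many embedded cycles of $\Gamma'$. For large $p$, none of these cycles lifts to a closed walk in the covering $\Sigma'_p$. So $\Sigma'_p$ has larger girth. By induction, the preimage of $W'$ in $\Sigma'_p$ is generic. By Corollary~\ref{cor:descent}, $W'$ is generic.

Taking $\Sigma'=\Sigma$, we get $[W]=\varphi_{g(W)}$. Hence $\cW\subseteq\cG$.

For the other inclusion, let $u$ be a mutable vertex. By the construction in the proof of Lemma~\ref{lem:rigid}, the restrictions of $\hA e_u$ to the triangles form a content. The mutable part of its $g$-vector is $-e_u$. Let $W_u$ be a web in good position with this content.

Given $g\in\Z^I$, a suitable product $z$ of the $x_u$, the $[W_u]$ and a frozen Laurent monomial has the form $x^gF(\hy)$, where $F$ has constant term $1$. By Section~\ref{ss:webs}, we can write $z=\sum_ha_h\varphi_h$ as a finite sum with $a_h\neq0$ and $\varphi_h\in\cW$. Write $h\preceq h'$ if $x^{h-h'}$ is a monomial in the $\hy_u$ with non-negative exponents. This is a partial order. Since $x^g$ occurs in $z$, we have $g\preceq h$ for some $h$ which is maximal among the indices of the sum. Then $x^h$ occurs in $z$, so $h\preceq g$. Thus $h=g$ and $\varphi_g\in\cW$. \qed

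\subsection{Proof of Corollary~\ref{cor:main}}
By Theorem~\ref{thm:main}, we may replace $\cW$ by $\cG$. Part (i) is then the parametrization of the components by $g$-vectors, and (ii) follows from Theorem~\ref{thm:P}. By Lemma~\ref{lem:unique}, the polynomials $F_g$ of a seed depend only on its quiver. Together with Theorem~\ref{thm:P}, this gives (iii). \qed

\section{An example}\label{sec:ex}

We illustrate the effect of a generic gluing along a diagonal which is not pure. Let $\Sigma$ be the quadrilateral with triangles $\Delta=(1,2,3)$ and $\Delta'=(2,1,4)$. In both triangles the diagonal $e$ is edge $1$. Let $u$ and $u'$ be the vertices with $x_u=x_{21}$ and $x_{u'}=x_{12}$. Consider the content
\[
M_\Delta=P(s_1)\oplus P(s_3),\qquad M_{\Delta'}=P(t_1)\oplus P(t_3).
\]
Then $M_e=L(u)\oplus L(u')$ and $x^{g(M)}=x_{32}x_{21}x_{14}/x_{12}$. The submodules of $M_e$ with dimension vector $(1,1)$ form two projective lines meeting in a point, so $G_e$ does not act transitively on them.

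The two strands cross. If we glue strand by strand, then $A\otimes M_t$ is uniserial with composition factors $u',c,u$ from the top. The associated function is
\[
x^{g(M)}\bigl(1+\hy_{u'}+\hy_{u'}\hy_c+\hy_{u'}\hy_c\hy_u\bigr)=w_3(v_4)\,w_2(v_1).
\]
This is the product of the functions of the two crossing arcs.

In $M_\Delta$ and in $M_{\Delta'}$, the frozen vertices generate a line at the vertex $u$. For the strandwise gluing these two lines agree. For generic $t$ they are different, so the composition factor $u$ disappears from $A\otimes M_t$. Since $x^{g(M)}\hy_{u'}\hy_c\hy_u=x_{31}x_{24}$, we get
\[
\varphi_{g(M)}=x^{g(M)}\bigl(1+\hy_{u'}+\hy_{u'}\hy_c\bigr)=w_3(v_4)\,w_2(v_1)-w_3(v_1)\,w_2(v_4).
\]
By \eqref{eq:H}, this is the function of the reduced web obtained by replacing the crossing by an $H$, in agreement with Theorem~\ref{thm:main}.

\end{document}
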